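\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,textwidth=6.18in,textheight=8.92in,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks,unicode]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\grade}{grade}
\newcommand{\dtimes}{\otimes^{\mathbb L}}
\newcommand{\Hev}{H^{\mathrm{ev}}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
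\newcommand{\fa}{\mathfrak a}

\begin{document}
\title[Quillen's finiteness conjecture for normal rings]{Quillen's finiteness
conjecture for the cotangent complex of normal rings in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A\to B$ be an essentially finite type map of Noetherian rings whose
cotangent complex has finite flat dimension $N$. Quillen conjectured that
$N\leq2$, and this was recently proved in positive residue characteristic.
We study characteristic zero. We show that $N$ is even if it exceeds two,
and that every component of the locus where the conjecture fails has
codimension at most one in $\Spec B$. The conjecture therefore holds, in every
characteristic, when $B$ is normal, and more generally when $B$ is a complete
intersection in codimension one. The proof rests on a nilpotence criterion for
decomposable cycles in a truncated minimal model. For arbitrary $B$ the
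conjecture is reduced to rings of dimension at most one, but is not settled.
\end{abstract}
\maketitle
\raggedbottom

\section{Introduction}\label{sec:intro}

Let $A\to B$ be a homomorphism of Noetherian rings, essentially of finite
type, with cotangent complex $L_{B/A}$. Quillen \cite{quillen} made two
predictions about maps for which this complex has finite flat dimension.

\medskip
\noindent\textbf{Conjecture I.}
When $\fd_BL_{B/A}$ and $\fd_AB$ are both finite, $A\to B$ is locally complete
intersection.

\medskip
\noindent\textbf{Conjecture II.}
When $\fd_BL_{B/A}$ is finite, it is at most two.

\medskip
Conjecture I is a theorem of Avramov and Halperin in characteristic zero
\cite{AH} and of Avramov in general \cite{avramov}; see \cite{BI} for
stronger forms. Conjecture II is now known in positive residue characteristic,
by work of Sch\"urg \cite{schurg} and Liu \cite{liu} that builds on Turner's
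\cite{turner}.

In characteristic zero, Conjecture II has been known for maps of finite flat
dimension, for maps between rings one of which is a complete intersection
\cite{avramov}, and for algebra retracts \cite{AI}. The method of
\cite{schurg} cannot be carried over. It proves the conjecture for surjections
of simplicial rings with finite Noetherian homotopy, and over $\mathbb Q$ that
statement is false (Remark~\ref{rem:remaining}). Our main result
(Theorem~\ref{thm:global}) holds without any hypothesis on the characteristic.

\begin{maintheorem}
Let $A\to B$ be an essentially finite type homomorphism of Noetherian rings
such that $N=\fd_BL_{B/A}$ is finite.
\begin{enumerate}
\item Either $N\leq2$ or $N$ is even.
\item If $\fq$ is minimal among the primes of $B$ with
$\fd_{B_\fq}(L_{B/A})_\fq>2$, then $\fq$ has height at most one.
\item If $B$ is normal, or more generally if $B_\fq$ is a complete
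intersection for every prime $\fq$ of height at most one, then $N\leq2$.
\end{enumerate}
\end{maintheorem}

At primes of positive residue characteristic we quote \cite{schurg}; the new
content is in characteristic zero. Part (1) extends to arbitrary
homomorphisms of Noetherian rings, and so does the normal case of (3) when $B$
is excellent (Corollary~\ref{cor:arbitrary}). We also prove the conjecture for
reduced $B$ whose localizations in codimension one are Golod or have codepth
at most three (Corollary~\ref{cor:reduced} and Remark~\ref{rem:golod}). We do
not prove Conjecture II in full. The two cases that remain are described in
Remark~\ref{rem:remaining}.

Here is an outline of the argument. Suppose that $A\to B$ is a local
surjection in characteristic zero, with minimal model $A[X]\simeq B$. The
variables of degree $i$ form a basis of the $i$-th term $F_i$ of a minimal
complex representing $L_{B/A}$. Assume that $N\geq3$, and let $2m$ be the
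largest even integer less than $N$. The proof has three steps.

First, we consider the truncated model $T=A[X_{\leq2m}]$. The differentials
$t_1,\dots,t_e$ of the variables of degree $2m+1$ are decomposable cycles of
$T$. Because the model is finite and $B$ has no higher homology, $H(T)$ is a
finite module over $B[t_1,\dots,t_e]$.

Second, we prove a nilpotence criterion (Theorem~\ref{thm:criterion}). If
$H(T)$ is finitely generated, a decomposable cycle of degree $2m$ becomes
nilpotent modulo the maximal ideal of $A$ and the classes whose degree is not
divisible by $2m$. To see this, we adjoin variables to $T$ to resolve the
residue field, and show that a fiber of $T$ on which the cycle is invertible
survives the process. Gulliksen's derivations show that each even class to be
killed is algebraic on this fiber. The absence of idempotents and a grading
modulo $2m$ then force it to be nilpotent. Sections~\ref{sec:idempotents}
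and~\ref{sec:criterion} carry this out.

Third, we apply the criterion to the $t_i$ in Section~\ref{sec:top}. If
$N=2m+1$, then $H(T)$ is generated by the $t_i$ and is unbounded, which
contradicts the criterion. If $N=2m+2$, the criterion shows that the map
$F_{N-1}\to F_{N-2}$ has nilpotent entries. It follows that the top
Andr\'e--Quillen homology is nonzero at every prime, or else exactly along the
determinant of $F_N\to F_{N-1}$. Krull's principal ideal theorem finishes the
proof.

Section~\ref{sec:quillen} contains the global statements, and
Section~\ref{sec:remaining} examines targets of dimension zero and one.

\subsection{Notation and conventions}\label{subsec:notation}

Rings are commutative. Dg algebras contain $\mathbb Q$, are
graded-commutative, and have a differential $d$ of degree $-1$. They are graded
by the nonnegative integers, or by $\mathbb Z/2m$ when we say so. We write
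$\Hev(E)$ for the even part of the homology $H(E)$; it is a commutative ring.
If $H(E)$ is bounded, $\sup E$ is its top degree.

The notation $E[X]$ stands for a semifree extension of $E$, polynomial on the
even variables and exterior on the odd ones. For one odd variable $x$, or one
even variable $y$, there are exact sequences of complexes
\begin{gather}
 0\longrightarrow E\longrightarrow E[x]\longrightarrow\Sigma^{|x|}E
 \longrightarrow0,\label{eq:odd}\\
 0\longrightarrow E\longrightarrow E[y]\xrightarrow{\ \partial/\partial y\ }
 \Sigma^{|y|}E[y]\longrightarrow0.\label{eq:even}
\end{gather}
Up to sign, the connecting map of \eqref{eq:odd} is multiplication by the
class $[dx]$.

Andr\'e--Quillen homology is denoted $D_i(B/A;M)=H_i(M\dtimes_BL_{B/A})$. Over
$\mathbb Q$ it can be computed from the K\"ahler differentials of any semifree
dg algebra resolution \cite{quillen}. For a surjection $A\to B$ of Noetherian
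local rings with residue field $k$ we put
\[
 N(B/A)=\fd_BL_{B/A}=\sup\{i:D_i(B/A;k)\neq0\}.
\]
We use the following result as an input.

\begin{theorem}[{\cite[Main Theorem]{schurg}; see also \cite{liu}}]
\label{thm:charp}
For a surjection $A\to B$ of Noetherian local rings with residue field of
positive characteristic, $N(B/A)<\infty$ implies $N(B/A)\leq2$.
\end{theorem}

\subsection*{Related work}

The idea behind the nilpotence criterion comes from Mathew's construction of
residue fields for Noetherian rational $\mathbf E_\infty$-rings \cite{mathew}.
There, classes are killed one at a time and idempotents are used to control the
result. Lemma~\ref{lem:koszul} is a chain-level form of a lemma in
\cite[\S2]{mathew}. We give direct proofs, because we need to keep track of
degrees modulo $2m$ and of classes coming from $A$.

The derivations of an acyclic closure are due to Gulliksen \cite{GL}.
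Truncations of a minimal model near a gap in its variables were studied by
Halperin \cite{halperin} and Avramov \cite{avramov} for maps of finite flat
dimension, and by Avramov and Iyengar \cite{AI} for almost small maps. The
grade and Hilbert series computations in Section~\ref{sec:remaining} follow
those of Avramov, Henriques and \c Sega \cite{AHS} for maps with $N\leq2$.

\section{Idempotents and the adjunction of variables}\label{sec:idempotents}

This section shows that certain adjunctions of variables neither annihilate a
dg algebra nor split it into a product. Only the parity of the grading
matters, so all dg algebras here are $\mathbb Z/2$-graded.

\begin{definition}
A dg algebra $E$ has \emph{connected spectrum} if the ring $\Hev(E)$ is
nonzero and has no idempotents other than $0$ and $1$.
\end{definition}

Recall that a derivation $\delta$ from a commutative ring to a module kills
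every idempotent $e$. Indeed, $(1-2e)\delta e=0$ and $(1-2e)^2=1$.

\begin{lemma}\label{lem:nilpotent-ideal}
If $J$ is a nilpotent dg ideal of $E$, every idempotent of $\Hev(E/J)$ lifts
to an idempotent of $\Hev(E)$.
\end{lemma}

\begin{proof}
By induction we may assume $J^2=0$. Then $H(J)$ is a module over $H(E/J)$, and
the connecting map $\Hev(E/J)\to H(J)$ is a derivation. An idempotent $e$
therefore lifts to a class $h\in\Hev(E)$. The kernel of $H(E)\to H(E/J)$ is
the image of $H(J)$ and has square zero. Hence $3h^2-2h^3$ is an idempotent
lifting $e$.
\end{proof}

\begin{lemma}\label{lem:koszul}
Let $f_1,\dots,f_r$ be even cycles of $E$, and put $K=E[x_1,\dots,x_r]$ with
$dx_i=f_i$. Assume one of the following.
\begin{enumerate}
\item[(a)] The ring $\Hev(E)$ is Noetherian and $H(E)$ is a finite module
over it.
\item[(b)] $r=1$ and $[f_1]$ is nilpotent.
\end{enumerate}
Then every idempotent of $\Hev(K)$ lies in the image of $\Hev(E)$.
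\end{lemma}

\begin{proof}
Form $E'=E[s_1,\dots,s_r,x_1,\dots,x_r]$, where the $s_i$ are even cycles and
$dx_i=f_i-s_i$. The inclusion $E\to E'$ is a quasi-isomorphism, and
$[s_i]=[f_i]$ in $H(E')$. Put $P_n=E'/(s_1^n,\dots,s_r^n)$, so that $P_1=K$.
By Lemma~\ref{lem:nilpotent-ideal}, an idempotent of $\Hev(K)$ lifts to
$\Hev(P_n)$ for every $n$. It suffices to show that for large $n$ the image of
$H(P_n)\to H(P_1)$ is contained in the image of $H(E')$.

The sequence $s_1^n,\dots,s_r^n$ is regular on $E'$, so its Koszul complex
over $E'$ is quasi-isomorphic to $P_n$, compatibly with the usual transition
maps. Filtering by exterior degree gives a filtration
$\Phi_0\subseteq\dots\subseteq\Phi_r=H(P_n)$. Here $\Phi_0$ is the image of
$H(E')$, and $\Phi_p/\Phi_{p-1}$ is naturally a subquotient of the Koszul
homology $H_p(f_1^n,\dots,f_r^n;H(E))$.

For $p>0$ these Koszul homology modules form a pro-zero system in $n$. In case
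(a) this is \cite[Exp.~II, Lemme~9]{SGA2}. In case (b) the transition maps
are multiplication by powers of $[f_1]$. Thus for each $n$ there is $n'>n$
such that $H(P_{n'})\to H(P_n)$ sends $\Phi_p$ into $\Phi_{p-1}$ for all
$p>0$. A composite of $r$ such maps has image in $\Phi_0$.
\end{proof}

\begin{proposition}\label{prop:connected}
Let $E$ be a dg algebra.
\begin{enumerate}
\item Let $v$ be either an even variable, or an odd variable with $[dv]$
nilpotent. If $E$ has connected spectrum, so does $E[v]$.
\item In case \textup{(a)} of Lemma~\ref{lem:koszul}, suppose that the classes
$[f_i]$ generate a maximal ideal $\fn$ of $\Hev(E)$. Then $K$ has connected
spectrum, and $H(K)$ is finite-dimensional over $\Hev(E)/\fn$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We claim that $\Hev(E)\to\Hev(E[v])$ has nil kernel and that its image
contains all idempotents. For odd $v$ this follows from \eqref{eq:odd} and
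Lemma~\ref{lem:koszul}. Let $v$ be even. The derivation $\partial/\partial v$
kills idempotents, so they lie in the image by \eqref{eq:even}. If a cycle
$c\in E$ equals $d(\sum v^ic_i)$ with $c_i\in E$, then $c=dc_0+(dv)c_1$. Since
$dv$ is odd, $[c]^2=0$. This proves the claim.

It follows that $\Hev(E[v])\neq0$. If $h\in\Hev(E)$ maps to an idempotent $e$,
then $h^2-h$ is nilpotent. Idempotents lift modulo the nilradical, so $h$ or
$1-h$ is nilpotent, and $e$ is $0$ or $1$.

(2) By \eqref{eq:odd}, each $H(E[x_1,\dots,x_i])$ is a finite
$\Hev(E)$-module, and it contains the quotient of $H(E[x_1,\dots,x_{i-1}])$
by $[f_i]$. By Nakayama's lemma and induction on $i$, its localization at
$\fn$ is nonzero. Hence $H(K)\neq0$. The ideal $\fn$ maps to zero in $H(K)$,
so $H(K)$ is finite-dimensional over $\Hev(E)/\fn$, and the image of $\Hev(E)$
is this field. Now apply Lemma~\ref{lem:koszul}.
\end{proof}

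\section{A nilpotence criterion}\label{sec:criterion}

In this section $(A,\fm,k)$ is a Noetherian local ring with $k$ of
characteristic zero. We fix a dg algebra $T=A[Y]$, where $Y$ is a finite set
of variables of positive degree and $dY_1\subseteq\fm$. An element of $T$ is
\emph{decomposable} if it lies in $\fm T+(Y)^2$.

We recall the acyclic closure $T[Z]\simeq k$; see \cite{GL} and
\cite[\S6.3]{IFR}. Write $T^{(j)}=T[Z_{\leq j}]$. The set $Z_1$ is chosen so
that $dZ_1$ lifts a minimal generating set of the maximal ideal of $H_0(T)$.
For $j\geq1$, the set $Z_{j+1}$ is chosen so that the classes of $dZ_{j+1}$
form a basis of the $k$-vector space $H_j(T^{(j)})$. Each $Z_j$ is finite, and
every element of $T[Z]$ of degree at most $j$ lies in $T^{(j)}$.

The first lemma is due to Gulliksen. We include its short proof.

\begin{lemma}\label{lem:derivations}
Let $v\in Z_j$.
\begin{enumerate}
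\item For $w\in Z_{j+1}$, the coefficient of $v$ in $dw$ lies in $\fm$.
\item There is a $T$-linear derivation $\theta_v$ of $T[Z]$ of degree $-j$,
commuting with $d$ in the graded sense, with $\theta_v(v)=1$ and
$\theta_v(w)=0$ for all other $w\in Z_{\leq j}$. It preserves each $T^{(i)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $dw=\sum_{u\in Z_j}a_uu+b$ with $a_u\in A$ and $b\in T^{(j-1)}$.
Then $\sum a_u[du]=0$ in $H(T^{(j-1)})$, and minimality gives $a_u\in\fm$.

(2) On $T^{(j)}$ take $\theta_v=\partial/\partial v$. Suppose $\theta_v$ has
been defined on $T^{(i)}$, with $i\geq j$, and let $w\in Z_{i+1}$. Then
$\theta_v(dw)$ is a cycle of degree $i-j$, and it lies in $\fm$ when $i=j$, by
(1). It is therefore a boundary in $T[Z]$, and we choose $\theta_v(w)$ with
$d\theta_v(w)=(-1)^j\theta_v(dw)$. The last assertion holds because $\theta_v$
lowers degrees.
\end{proof}

Let $A[Z']\simeq k$ be the acyclic closure over $A$, with stages $A^{(j)}$. It
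is a minimal free resolution \cite[Theorem~6.3.5]{IFR}, that is,
$d(A[Z'])\subseteq\fm A[Z']$. Choose a morphism of dg $A$-algebras
$\iota\colon A[Z']\to T[Z]$. It is a quasi-isomorphism, and it induces maps
\[
 \iota_j\colon H_j(A^{(j)})\longrightarrow H_j(T^{(j)})\qquad(j\geq1).
\]
If $w$ has degree $j+1$ in $T[Z]$, and $a_v\in A$ is the coefficient of
$v\in Z_{j+1}$ in $w$, then
\begin{equation}\label{eq:coefficients}
 [dw]=\sum_{v\in Z_{j+1}}a_v[dv]\quad\text{in }H_j(T^{(j)}).
\end{equation}
By Lemma~\ref{lem:derivations}(1), the complex $kZ\simeq L_{k/T}$ has zero
differential. So \eqref{eq:coefficients} identifies $\iota_j$ with the natural
map $D_{j+1}(k/A;k)\to D_{j+1}(k/T;k)$.

\begin{lemma}\label{lem:from-base}
Let $j>0$ be even.
\begin{enumerate}
\item Every class in the image of $\iota_j$ is nilpotent in $H(T^{(j)})$.
\item The class of every decomposable cycle $t\in T$ of degree $j$ lies in the
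image of $\iota_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A cycle $z\in A^{(j)}$ of degree $j$ is a boundary in $A[Z']$, so it lies
in $\fm A^{(j)}$. Write $z=\sum_{u\in Z_1'}(du)b_u$ with $b_u\in A^{(j)}$.
Then $z$ is homologous in $A^{(j)}$ to $\sum u\,db_u$. This element lies in
the ideal generated by finitely many odd variables, and that ideal is
nilpotent.

(2) Write $t=dw$ in $T[Z]$. The complexes of indecomposables of $A[Z']$ and of
$T[Z]=A[Y,Z]$ are $kZ'$ and $kY\oplus kZ$. Both compute $L_{k/A}$, so $\iota$
induces a quasi-isomorphism between them. Since $t$ is decomposable, $w$
defines a cycle in $kY\oplus kZ$. By Lemma~\ref{lem:derivations}(1), all
boundaries of this complex lie in $kY$. Hence there is $w'\in AZ'_{j+1}$ such
that $\iota(w')$ and $w$ have the same $Z_{j+1}$-coefficients modulo $\fm$.
Now \eqref{eq:coefficients} gives $[t]=\iota_j[dw']$.
\end{proof}

The next lemma is where finiteness of homology enters.

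\begin{lemma}\label{lem:invariants}
Assume that $A$ contains its residue field $k$. Let $K$ be a
$\mathbb Z/2$-graded dg $T$-algebra with $H(K)$ finite-dimensional over $k$.
Put $K^{(j)}=K\otimes_TT^{(j)}$, and extend the derivations $\theta_v$ to it
$K$-linearly. Then
\[
 W=\{h\in H(K^{(j)}):\theta_vh=0\text{ for all }v\in Z_{\leq j}\}
\]
is a finite-dimensional $k$-algebra.
\end{lemma}

\begin{proof}
Clearly $W$ is a subalgebra. List the variables of $Z_{\leq j}$ in order of
nondecreasing degree. Order exponent vectors lexicographically, with later
variables more significant. This order is invariant under translation, and it
well-orders the monomials $Z^\alpha$. Let $G_{\leq\alpha}$ and $G_{<\alpha}$
be the $K$-spans of the monomials $Z^\beta$ with $\beta\leq\alpha$ and
$\beta<\alpha$. The differential of a variable involves only earlier
variables, so these spans are subcomplexes. Taking the coefficient of
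$Z^\alpha$ identifies $H(G_{\leq\alpha}/G_{<\alpha})$ with $H(K)$, and gives a
map
\[
 \lambda_\alpha\colon H(G_{\leq\alpha})\longrightarrow H(K).
\]

Let $\epsilon_v$ be the exponent vector of $v$. If $w\neq v$ and
$\theta_v(w)\neq0$, then $w$ comes after $v$, and $\theta_v(w)$ involves only
variables before $w$. So $\theta_v(Z^\beta)-\partial Z^\beta/\partial v$
involves only monomials smaller than $\beta-\epsilon_v$. Consequently, if $v$
divides $Z^\alpha$, then $\theta_v$ maps $G_{\leq\alpha}$ into
$G_{\leq\alpha-\epsilon_v}$, and
\begin{equation}\label{eq:leading}
 \lambda_{\alpha-\epsilon_v}\circ\theta_v=\pm\alpha_v\lambda_\alpha,
 \qquad\alpha_v\neq0.
\end{equation}

Define subspaces $U_\alpha\subseteq W_\alpha$ of $H(K)$ as follows. They are
the images under $\lambda_\alpha$ of the classes in $H(G_{\leq\alpha})$ that
map to $0$, respectively into $W$, in $H(K^{(j)})$. Filter $W$ by its
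intersections with the images of the $H(G_{\leq\alpha})$. The $\alpha$-th
graded piece is $W_\alpha/U_\alpha$, so
$\dim W=\sum_\alpha\dim W_\alpha/U_\alpha$. By \eqref{eq:leading},
\[
 U_\alpha\subseteq W_\alpha\subseteq U_{\alpha-\epsilon_v}
 \quad\text{whenever $v$ divides $Z^\alpha$}.
\]
If $U_\alpha\neq W_\alpha$, it follows that $\dim U_\beta>\dim U_\alpha$ for
every proper divisor $Z^\beta$ of $Z^\alpha$. Thus $Z^\alpha$ is minimal under
divisibility among the monomials with its value of $\dim U$. Only finitely
many values occur, and for each of them Dickson's lemma leaves finitely many
minimal monomials. Hence $\dim W$ is finite.
\end{proof}

We can now prove the criterion. Its second part is needed only in
Section~\ref{sec:remaining}.

\begin{theorem}\label{thm:criterion}
Suppose that $H(T)$ is a finitely generated $A$-algebra. Let $m\geq1$, and let
$t\in T$ be a decomposable cycle of degree $2m$.
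\begin{enumerate}
\item The class $[t]$ is nilpotent modulo the ideal of $\Hev(T)$ generated by
$\fm$ and by all $H_{2i}(T)$ with $m\nmid i$.
\item If $\iota_j$ is surjective for all even $j$ with $0<j<2m$, then $[t]$ is
nilpotent modulo $\fm\Hev(T)$.
\end{enumerate}
\end{theorem}

\begin{proof}
There is a flat local map $A\to A'$ such that $A'$ is a complete Noetherian
local ring, $\fm A'$ is its maximal ideal, and its residue field is
algebraically closed. This base change commutes with homology and with acyclic
closures, and the conclusions descend along it. So we may assume that $k$ is
algebraically closed and contained in $A$.

Let $\fa$ be the ideal in (1) or (2), and suppose that $[t]$ is not nilpotent
modulo $\fa$. Since $\Hev(T)/\fa$ is a finitely generated $k$-algebra, there
is a maximal ideal $\fn\supseteq\fa$, with residue field $k$, that does not
contain $[t]$. Choose even cycles $f_1,\dots,f_r$ whose classes generate
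$\fn$, and put
\[
 K=T[x_1,\dots,x_r],\qquad dx_i=f_i.
\]
In case (1) the ideal $\fn$ contains all even components of degree not
divisible by $2m$, so it is homogeneous for the grading modulo $2m$. We then
choose the $f_i$ homogeneous modulo $2m$, which makes $K$ a
$\mathbb Z/2m$-graded dg algebra. In case (2) we regard $K$ as
$\mathbb Z/2$-graded. By Proposition~\ref{prop:connected}(2), $K$ has
connected spectrum and $H(K)$ is finite-dimensional. The image of $[t]$ in
$H(K)$ is a nonzero scalar.

We show by induction that $K^{(j)}=K\otimes_TT^{(j)}$ has connected spectrum
for $0\leq j\leq2m$. Suppose this holds for some $j<2m$, and adjoin the
variables of $Z_{j+1}$ one at a time. If $j$ is odd, they are even, and
Proposition~\ref{prop:connected}(1) applies. If $j$ is even, the same
proposition applies once we know that
\[
 y=[dw]\in H(K^{(j)})\quad\text{is nilpotent for every }w\in Z_{j+1}.
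\]
For $j=0$ we have $dw\in\fm$, so $y=0$. For $j>0$ in case (2), nilpotence
follows from Lemma~\ref{lem:from-base}(1).

It remains to treat even $j$ with $0<j<2m$ in case (1). For $v\in Z_{\leq j}$
we have $\theta_v(dw)=\pm d\theta_v(w)$, and $\theta_v(w)\in T^{(j)}$ because
its degree is at most $j$. Thus $\theta_vy=0$. By Lemma~\ref{lem:invariants},
the algebra $k[y]$ is finite-dimensional. It has no idempotents other than $0$
and $1$, so $y-c$ is nilpotent for some $c\in k$. Let $\zeta\in k$ be a
primitive $2m$-th root of unity. Multiplying the component of degree $i$ by
$\zeta^i$ defines an automorphism of the $k$-algebra $H(K^{(j)})$, so
$\zeta^jy-c$ is nilpotent as well. As $\zeta^j\neq1$, the class $y$ is
nilpotent. This completes the induction.

In particular $H(K^{(2m)})\neq0$, and the image of $[t]$ in this ring is a
unit. But $[t]$ is nilpotent in $H(T^{(2m)})$ by Lemma~\ref{lem:from-base}, a
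contradiction.
\end{proof}

\section{The top of the cotangent complex}\label{sec:top}

Let $A\to B$ be a surjection of Noetherian local rings whose residue field $k$
has characteristic zero, and let $\fm$ be the maximal ideal of $A$. Fix a
minimal model $A[X]\xrightarrow{\sim}B$ \cite[\S7.2]{IFR}. Thus the variables
have positive degree, each set $X_i$ is finite, and the differential of every
variable is decomposable. Put $e_i=|X_i|$.

The cotangent complex $L_{B/A}$ is represented by a minimal complex
$(F,\partial)$ of free $B$-modules. The module $F_i$ has basis $X_i$, and
$\partial x$ is the part of $dx$ that is linear in the variables. In
particular,
\[
 N=N(B/A)=\sup\{i:e_i\neq0\}.
\]
For $m\geq1$ put $T_m=A[X_{\leq2m}]$. Its homology is finite over
$H_0(T_m)=B$ in each degree. We list $X_{2m+1}$ as $x_1,\dots,x_e$ and write
$t_i=dx_i$. These are decomposable cycles of degree $2m$ in $T_m$.

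If $E$ is a dg algebra and $y$ is an even variable of positive degree, then
\eqref{eq:even} shows that
\begin{equation}\label{eq:sup-even}
 H(E[y])\text{ bounded}\quad\Longrightarrow\quad
 H(E)\text{ bounded and }\sup E=\sup E[y]+|y|-1.
\end{equation}

\begin{lemma}\label{lem:finite}
Suppose that $H(T_{m+1})$ is bounded. Then $H(T_m)$ is a finite module over
the $B$-subalgebra generated by $[t_1],\dots,[t_e]$.
\end{lemma}

\begin{proof}
Put $E_i=T_m[x_1,\dots,x_i]$. Let $P=B[\tau_1,\dots,\tau_e]$ be a polynomial
ring, acting on each $H(E_i)$ by $\tau_l\mapsto[t_l]$. The algebra $T_{m+1}$
is obtained from $E_e$ by adjoining even variables. By \eqref{eq:sup-even},
$H(E_e)$ is bounded, and hence finite over $P$. Suppose that $H(E_i)$ is
finite over $P$. By \eqref{eq:odd}, $H(E_{i-1})/\tau_iH(E_{i-1})$ is a
submodule of it, so it is finite as well. Since $\tau_i$ has positive degree,
$H(E_{i-1})$ is finite over $P$. Descending induction on $i$ proves the lemma.
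\end{proof}

\begin{proposition}\label{prop:bounded-quotient}
Suppose that $H(T_{m+1})$ is bounded. Let $\overline H$ be a graded quotient
ring of $\Hev(T_m)$ that is concentrated in degrees divisible by $2m$. Then
$\overline H$ is bounded.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:finite}, $H(T_m)$ is a finitely generated $A$-algebra.
Theorem~\ref{thm:criterion}(1) shows that each $[t_i]$ is nilpotent in
$\overline H/\fm\overline H$. This ring is a finite module over the
$k$-algebra generated by the $[t_i]$, so it is bounded. Apply Nakayama's lemma
in each degree.
\end{proof}

The first application is the parity statement.

\begin{theorem}\label{thm:parity}
If $3\leq N<\infty$, then $N$ is even.
\end{theorem}

\begin{proof}
Suppose $N=2m+1$ with $m\geq1$. Then $e\geq1$, and
$T_{m+1}=T_m[x_1,\dots,x_e]$ has homology $B$. Put $E_i=T_m[x_1,\dots,x_i]$.
We show by descending induction that $H(E_i)$ is generated as a $B$-algebra by
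$[t_{i+1}],\dots,[t_e]$. This is clear for $i=e$.

If it holds for some $i\geq1$, then $H(E_{i-1})\to H(E_i)$ is surjective. By
\eqref{eq:odd}, $[t_i]$ is then a non-zero-divisor on $H(E_{i-1})$ with
quotient $H(E_i)$. As $[t_i]$ has positive degree, the assertion follows for
$i-1$.

Thus $H(T_m)$ is concentrated in degrees divisible by $2m$. It is unbounded,
because $[t_1]$ is a non-zero-divisor. This contradicts
Proposition~\ref{prop:bounded-quotient}.
\end{proof}

When $N$ is even, the same proposition controls the second differential from
the top of $F$.

\begin{proposition}\label{prop:nilpotent-entries}
If $N=2m+2$ with $m\geq1$, then the matrix of
$\partial\colon F_{2m+1}\to F_{2m}$ has nilpotent entries.
\end{proposition}

\begin{proof}
Let $\fq$ be a prime of $B$, and give the polynomial ring $(B/\fq)[X_{2m}]$
the zero differential. Consider the map of $A$-algebras
\[
 \phi\colon T_m\longrightarrow(B/\fq)[X_{2m}]
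\]
that fixes $X_{2m}$ and kills $X_{<2m}$. It is a map of dg algebras, since
$dX_1$ maps to zero in $B$ and the target vanishes in degrees
$1,\dots,2m-1$. The image $\overline H$ of $\Hev(T_m)$ is a domain
concentrated in degrees divisible by $2m$. Since $T_{m+1}\simeq B$,
Proposition~\ref{prop:bounded-quotient} shows that $\overline H$ is bounded. A
bounded graded domain vanishes in positive degrees, so $\phi(t_i)=0$ for all
$i$. But $\phi(t_i)$ is the reduction of $\partial x_i$ modulo $\fq$. Hence
the entries of $\partial$ lie in every prime of $B$.
\end{proof}

\begin{theorem}\label{thm:purity}
Suppose that $3\leq N<\infty$, and put
\[
 V=\{\fq\in\Spec B:D_N(B/A;k(\fq))\neq0\}.
\]
Either $V=\Spec B$, or $e_N=e_{N-1}$ and $V$ is the zero locus of the
determinant of $\partial\colon F_N\to F_{N-1}$. In both cases, the primes
minimal in $V$ have height at most one.
\end{theorem}

\begin{proof}
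By Theorem~\ref{thm:parity}, $N$ is even. The set $V$ consists of the primes
$\fq$ for which $F_N\otimes k(\fq)\to F_{N-1}\otimes k(\fq)$ is not injective.
Suppose that $\fq\notin V$, and let $\fp$ be its preimage in $A$. Then
$N(B_\fq/A_\fp)\leq N-1$. As $N-1$ is odd and at least three,
Theorem~\ref{thm:parity} gives $N(B_\fq/A_\fp)\leq N-2$. Therefore
\[
 0\longrightarrow F_N\otimes k(\fq)\longrightarrow F_{N-1}\otimes k(\fq)
 \longrightarrow F_{N-2}\otimes k(\fq)
\]
is exact. The last map is zero by Proposition~\ref{prop:nilpotent-entries}, so
$e_N=e_{N-1}$. This gives the description of $V$. The assertion on heights is
Krull's principal ideal theorem.
\end{proof}

\section{Quillen's conjecture for normal rings}\label{sec:quillen}

\subsection{Local consequences of parity}

Parity prevents cancellation at the top of the Jacobi--Zariski sequence.

\begin{corollary}\label{cor:composition}
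Let $Q\to A\to B$ be surjections of Noetherian local rings with residue field
$k$ of characteristic zero. If $M=\max\{N(A/Q),N(B/A)\}$ satisfies
$3\leq M<\infty$, then $N(B/Q)=M$.
\end{corollary}

\begin{proof}
With coefficients in $k$, the Jacobi--Zariski sequence gives $D_i(B/Q)=0$ for
$i>M$, and an exact sequence
\[
 0\longrightarrow D_M(A/Q)\longrightarrow D_M(B/Q)\longrightarrow D_M(B/A)
 \longrightarrow D_{M-1}(A/Q).
\]
If $N(A/Q)=M$, we are done. Otherwise $N(B/A)=M$, and $M$ is even by
Theorem~\ref{thm:parity}. The same theorem excludes $N(A/Q)=M-1$. So the last
term vanishes and $D_M(B/Q)\neq0$.
\end{proof}

The following case of the conjecture is due to Avramov \cite{avramov}. It is
the input at primes of small height.

\begin{corollary}\label{cor:ci}
Let $A\to B$ be a surjection of Noetherian local rings with residue field of
characteristic zero and $N(B/A)<\infty$. If $A$ or $B$ is a complete
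intersection, then $N(B/A)\leq2$.
\end{corollary}

\begin{proof}
Complete both rings, and choose a surjection $Q\to A$ with $Q$ regular local.
If $B$ is a complete intersection, then $N(B/Q)\leq1$. The Jacobi--Zariski
sequence shows that $N(A/Q)$ is finite, and Corollary~\ref{cor:composition}
gives $N(B/A)\leq2$. If $A$ is a complete intersection, then $N(B/Q)$ is
finite. Conjecture I \cite{AH,avramov} shows that $B$ is a complete
intersection, and the first case applies.
\end{proof}

\subsection{The global statements}

\begin{theorem}\label{thm:global}
The Main Theorem holds. In part \textup{(3)} it suffices that, for every prime
$\fq$ of $B$ of height at most one and residue characteristic zero, one of the
rings $B_\fq$ and $A_{\fq\cap A}$ is a complete intersection.
\end{theorem}

\begin{proof}
For $\fq\in\Spec B$ put $N_\fq=\fd_{B_\fq}(L_{B/A})_\fq$, so that $N$ is the
largest of the $N_\fq$. Let $\fq$ be a prime with $N_\fq\geq3$, and put
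$\fp=\fq\cap A$. Choose a factorization
\[
 A_\fp\longrightarrow A'\twoheadrightarrow B_\fq
\]
in which $A'$ is a localization of a polynomial ring over $A_\fp$ at a prime
above $\fp$. For $i\geq2$ the functors $D_i(B/A;-)$ and $D_i(B_\fq/A';-)$
agree on $B_\fq$-modules. Thus $N(B_\fq/A')=N_\fq$. By
Theorem~\ref{thm:charp}, the field $k(\fq)$ has characteristic zero.
Theorem~\ref{thm:parity} now shows that $N_\fq$ is even, which proves (1).

Suppose in addition that $\fq$ is minimal with $N_\fq\geq3$. For the map
$A'\to B_\fq$, the set $V$ of Theorem~\ref{thm:purity} is then the closed
point. Hence $\dim B_\fq\leq1$, which proves (2).

By Corollary~\ref{cor:ci}, neither $B_\fq$ nor $A'$ is a complete intersection
for such a $\fq$. Then $A_\fp$ is not one either. This proves (3) in the
stronger form, since a normal ring is regular in codimension one.
\end{proof}

Cohen factorizations remove the finite type hypothesis.

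\begin{corollary}\label{cor:arbitrary}
Let $A\to B$ be any homomorphism of Noetherian rings such that
$N=\fd_BL_{B/A}$ is finite. Then $N\leq2$ or $N$ is even. If $B$ is excellent
and normal, then $N\leq2$.
\end{corollary}

\begin{proof}
Suppose $N\geq3$. By \cite[(S.29)]{andre}, flat dimension is detected by
residue fields, so $D_N(B/A;k(\fq))\neq0$ for some prime $\fq$. Take a Cohen
factorization $A_{\fq\cap A}\to A'\twoheadrightarrow\widehat{B_\fq}$
\cite[Theorem~1.1]{AFH}. By \cite[Lemma~1.7]{avramov},
\[
 D_i(B/A;k(\fq))\cong D_i(\widehat{B_\fq}/A';k(\fq))\qquad(i\geq2).
\]
Hence $N(\widehat{B_\fq}/A')=N$. If $B$ is excellent and normal, then
$\widehat{B_\fq}$ is normal. Both assertions now follow from the Main Theorem
applied to $A'\to\widehat{B_\fq}$.
\end{proof}

\section{Targets of dimension zero and one}\label{sec:remaining}

The Main Theorem reduces Conjecture II to local rings $B$ of dimension at most
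one. We now relate this problem to the homotopy Lie algebra $\pi^*(B)$
\cite[\S10]{IFR}.

Return to the setting of Section~\ref{sec:top}, and let $I$ be the kernel of
$A\to B$. In characteristic zero, the map of graded Lie algebras
$\pi^i(B)\to\pi^i(A)$ is dual to $D_i(k/A;k)\to D_i(k/B;k)$. The cokernel of
the latter embeds in $D_{i-1}(B/A;k)$. So if $N$ is finite, the kernel of
$\pi^*(B)\to\pi^*(A)$ is a finite-dimensional ideal. In that case we put
\[
 \chi=e_1-e_2+e_3-\cdots.
\]

\begin{theorem}\label{thm:bounded}
Suppose that $3\leq N<\infty$, and that $\pi^i(B)\to\pi^i(A)$ is injective for
all odd $i$ with $3\leq i\leq N-3$. Then
\begin{enumerate}
\item $D_N(B/A;k(\fq))\neq0$ for every prime $\fq$ of $B$;
\item $\chi>\grade I$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:parity}, $N$ is even. We first show by descending
induction that $H(T_m)$ is bounded for all $m\geq1$. For $2m\geq N$ we have
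$T_m\simeq B$. Let $2m\leq N-2$, and suppose that $H(T_{m+1})$ is bounded.
Since $D_i(B/T_m;k)=0$ for $i\leq2m$, the map $D_i(k/T_m;k)\to D_i(k/B;k)$ is
bijective for $i\leq2m$. The hypothesis therefore says that the maps $\iota_j$
for $T_m$ are surjective when $j$ is even and $0<j<2m$. By
Lemma~\ref{lem:finite} and Theorem~\ref{thm:criterion}(2), each $[t_i]$ is
nilpotent modulo $\fm$. So $H(T_m)/\fm H(T_m)$ is bounded, and Nakayama's
lemma shows that $H(T_m)$ is bounded.

Put $a_m=\sup T_m\geq0$. If $2m<N$, then $T_m\to B$ is not a
quasi-isomorphism, and $a_m>0$. By \eqref{eq:odd}, adjoining an odd variable
$x$ of degree at least three to a dg algebra with bounded homology raises the
top degree by $|x|$, because $[dx]$ kills the top homology. Computing
$\sup T_m[X_{2m+1}]$ in this way and also by \eqref{eq:sup-even}, we obtain
\begin{equation}\label{eq:amplitudes}
 a_m-a_{m+1}=(2m+1)(e_{2m+2}-e_{2m+1}).
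\end{equation}
For $2m=N-2$ this gives $e_N>e_{N-1}$. Thus $F_N\to F_{N-1}$ is not injective
over any residue field, which proves (1).

The Koszul complex $A[X_1]$ has top homology in degree $e_1-\grade I$. By
\eqref{eq:sup-even} this degree is also $a_1+e_2$. Together with
\eqref{eq:amplitudes}, this yields
\[
 \chi-\grade I=a_1-\sum_{m\geq1}\frac{a_m-a_{m+1}}{2m+1}
 =\frac23\,a_1+\sum_{m\geq2}\Bigl(\frac1{2m-1}-\frac1{2m+1}\Bigr)a_m>0.
 \qedhere
\]
\end{proof}

The hypothesis of the theorem is empty for $N=4$. For all $N$ it follows from
a condition on $B$ alone.

\begin{definition}
A local ring $B$ satisfies \emph{condition} (R) if every finite-dimensional
graded ideal of $\pi^*(B)$ vanishes in all odd degrees $i\geq3$.
\end{definition}

\begin{remark}\label{rem:golod}
We know of no ring that fails (R). The condition would always hold if the
radical of $\pi^*(B)$ were concentrated in degrees at most two, which is an
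old question; see \cite{AH}.

Condition (R) does hold if there is a Golod homomorphism from a complete
intersection onto $\widehat B$. This covers Golod rings and rings of codepth
at most three \cite{AKM}. Indeed, in that case $\pi^*(B)$ has an ideal that is
a free Lie algebra and contains $\pi^{\geq3}(B)$ \cite{golod}. A free Lie
algebra on two or more generators has trivial center, so it has no nonzero
finite-dimensional graded ideal. With at most one generator, $\pi^*(B)$ is
finite-dimensional. Then $B$ is a complete intersection \cite{gulliksen} and
$\pi^{\geq3}(B)=0$.
\end{remark}

\begin{corollary}\label{cor:reduced}
Let $A\to B$ be an essentially finite type homomorphism of Noetherian rings
such that $N=\fd_BL_{B/A}$ is finite. Then $N\leq2$ in each of the following
cases.
\begin{enumerate}
\item $B$ is a complete intersection at its minimal primes \textup{(}for
instance, $B$ is reduced\textup{)}, and $B_\fq$ satisfies \textup{(R)} for
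every prime $\fq$ of height one.
\item $B$ is a complete intersection at its minimal primes, and $N\leq5$.
\item $A$ is a positively graded Cohen--Macaulay algebra of finite type over a
field, $B=A/I$ with $I$ homogeneous, and either $N\leq5$ or $B$ satisfies
\textup{(R)} at its irrelevant ideal.
\end{enumerate}
\end{corollary}

\begin{proof}
In cases (1) and (2), suppose that $\fq$ is minimal with $N_\fq\geq3$, and
form $A'\twoheadrightarrow B_\fq$ as in the proof of
Theorem~\ref{thm:global}. That proof shows that $k(\fq)$ has characteristic
zero, that $N_\fq$ is even, and that $\fq$ has height exactly one.
Theorem~\ref{thm:bounded} applies, by (R) in case (1) and because $N_\fq=4$ in
case (2). Its first assertion contradicts the minimality of $\fq$.

In case (3), $N$ can be computed at the irrelevant ideal, and by
Theorem~\ref{thm:charp} we may assume that the characteristic is zero. The
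minimal model can be chosen homogeneous, with variables $x$ of positive
internal degree $w_x$. Comparing Hilbert series gives
\[
 \operatorname{Hilb}_B(s)=\operatorname{Hilb}_A(s)
 \prod_{|x|\text{ odd}}(1-s^{w_x})\prod_{|x|\text{ even}}(1-s^{w_x})^{-1}.
\]
The orders of the poles at $s=1$ show that $\chi=\dim A-\dim B$. This equals
$\grade I$, since $A$ is Cohen--Macaulay. If $N\geq3$, this contradicts
Theorem~\ref{thm:bounded}(2).
\end{proof}

\begin{remark}\label{rem:remaining}
By Theorems~\ref{thm:global} and~\ref{thm:bounded}, any counterexample to
Conjecture II gives a local surjection $A\to B$ in characteristic zero, with
$N$ even, of one of two kinds.
\begin{enumerate}
\item[(i)] $B$ is Artinian and not a complete intersection, and $N\geq4$.
\item[(ii)] $B$ has dimension one and fails (R), and $N\geq6$.
\end{enumerate}
We have not been able to exclude either kind. An argument for (i) has to use
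that $A$ has no higher homology. Indeed, let $w$ be a variable of degree
$2m+1$ with $dw=0$. Then $\mathbb Q[w]$ has finite-dimensional homology, and
the cotangent complex of $\mathbb Q[w]\to\mathbb Q$ is
$\Sigma^{2m+2}\mathbb Q$. The map $\mathbb Q\to\mathbb Q[w]$ shows in the same
way that Theorem~\ref{thm:parity} fails if $B$ is allowed higher homology.
\end{remark}

\end{document}
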